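\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmrk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Scal}{\operatorname{Scalar}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}
\newcommand{\td}{\tilde d}

\begin{document}

\title[Ricci Flow from Limits with Scalar Curvature Bounds]{Uniqueness of Ricci Flow from Limit Spaces with a Lower Bound on Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
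Gromov asked for a notion of nonnegative scalar curvature on limits of Riemannian manifolds. One proposal is to smooth the limit by Ricci flow, and this raises the question of whether the space determines the flow. We prove that in dimension three it does, with no lower curvature bound on the flow except one on scalar curvature. The flows must satisfy scale invariant estimates, and each point of the space must have at least one tangent cone of nonnegative curvature. We assume no smallness of the singularities and nothing about the size of the singular set. We obtain a generalized lower scalar curvature bound which depends only on the distance function. We also show that the extreme limit space of Sormani, Tian and Wang has exactly one such flow, and that this flow has nonnegative scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

Limits of manifolds with a lower bound on sectional or Ricci curvature inherit that bound in a generalized sense. Gromov asked for a similar theory for scalar curvature \cite{Gromov}; see \cite{Sormani} for the resulting conjectures. One approach is to smooth the limit by Ricci flow, which preserves lower bounds on scalar curvature. Bamler used this to study $C^0$ convergence \cite{Bamler}, and Burkhardt-Guim made it into a definition for continuous metric tensors \cite{BG}.

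Limit spaces can be far more singular than this. They may have vertices and edges. Sormani, Tian and Wang found a limit whose metric tensor is unbounded along two circles and whose Ricci curvature has no lower bound, and they asked whether a Ricci flow with nonnegative scalar curvature comes out of it \cite{STW}. Tian asked whether such flows can be used to define scalar curvature bounds \cite[Question 6.1]{Tian}. These flows are normally built as subsequential limits, so it is not clear that they are determined by the space. We prove that they are, within the following class.

\begin{defn}\label{defn-tame}
Let $A\ge1$ and let $\omega:[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\omega(0)=0$ and $\omega(\rho)/\rho\to0$ as $\rho\to\infty$. Let $g(t)$, $t\in(0,T]$, be a complete Ricci flow on a connected three-manifold $M$, with distance functions $d_t$, and let $d$ be a metric on $M$. We call $g$ an $(A,\omega)$-{\em tame flow from} $X=(M,d)$ if
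\be\label{tame-1}
|\Rm|\le A/t,\qquad \inj(g(t))\ge\sqrt t/A,
\ee
and
\be\label{tame-2}
|d_t-d|\le\sqrt t\;\omega\big(d/\sqrt t\big).
\ee
We call it {\em tame} if this holds for some $A$ and $\omega$.
\end{defn}

Condition (\ref{tame-1}) is the usual smoothing estimate. Condition (\ref{tame-2}) is a scale invariant way of saying that $d_t\to d$, with no prescribed rate.

\begin{thm}[Uniqueness]\label{thm-main}
Let $g(t)$ and $\tg(t)$, $t\in(0,T]$, be tame flows from $X$ and $\tilde X$ whose scalar curvatures are bounded from below. Suppose that at every point $X$ has at least one tangent cone with nonnegative curvature in the sense of Alexandrov. Then every isometry $X\to\tilde X$ is smooth and is an isometry from $g(t)$ to $\tg(t)$ for all $t$.

If both flows are $(A,\omega)$-tame, the following weaker hypothesis suffices, for some $\delta=\delta(A,\omega)>0$: for each $z\in X$ there are arbitrarily small $r$ such that $(X,d/r,z)$ is $\delta$-close, in the pointed Gromov-Hausdorff sense, to an Alexandrov space of nonnegative curvature.
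\end{thm}

The hypothesis on tangent cones is suited to scalar curvature, because the cone over a smooth surface has nonnegative scalar curvature exactly when it has nonnegative sectional curvature. It implies no curvature bound on $X$ itself. It holds for all continuous metric tensors, for noncollapsed Ricci limit spaces, and for the space in \cite{STW}.

For smooth initial metrics, see the uniqueness theorems of Chen-Zhu \cite{CZ} and Lee \cite{Lee}. For singular spaces, Richard treated Alexandrov surfaces \cite{Richard}, and Deruelle treated positively curved expanding solitons from cones with smooth links \cite{Deruelle}. Deruelle, Schulze and Simon compared flows with a lower Ricci bound whose initial space is Reifenberg and locally bi-Lipschitz to Euclidean space \cite{DSS}. The closest work is that of Flower \cite{Flower} and Flower-Lee-Schulze \cite{FLS}. The latter proves uniqueness for flows of nonnegative sectional curvature, and for compact flows under weaker conditions when the size of the initial singular set is restricted. See also \cite{CLL}. In dimensions five and higher, a cone can have many flows \cite{AK}.

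In Section~\ref{Sect-tame} we show that two flows from the same space differ near $(x,t)$ by at most a power of their scale invariant scalar curvatures at that point [Proposition~\ref{prop-power}].

In Section~\ref{Sect-stable} we prove that a small difference between the flows decays [Theorem~\ref{thm-stable}]. The barrier is a concave function of the scalar curvature, and dimension three enters through an inequality of Anderson and Chow \cite{AC}. That inequality was used by Bamler and Kleiner to prove uniqueness of flows through singularities \cite{BK}; see also \cite{DOS} for the stability of three dimensional expanders with positive scalar curvature. We deduce that if uniqueness fails on $X$, then it fails on every tangent cone at some point [Proposition~\ref{prop-point}].

In Section~\ref{Sect-cones} we prove uniqueness for cones and complete the proof of Theorem~\ref{thm-main}. The main step is to show that a tame flow with nonnegative scalar curvature from a nonnegatively curved cone has nonnegative sectional curvature.

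In Section~\ref{Sect-limit} we define the generalized scalar curvature bound [Theorem~\ref{thm-scalar}] and answer the question of Sormani, Tian and Wang [Theorem~\ref{thm-extreme}]. We close with what remains open.

\section{Tame Ricci Flows}\label{Sect-tame}

In Subsection~\ref{sub-heat} we collect basic facts. In Subsection~\ref{sub-control} we bound the curvature tensor by the scalar curvature, and in Subsection~\ref{sub-power} we compare two flows where their scalar curvatures are small.

We write $R$ for scalar curvature and $\Box=\partial_t-\Delta_{g(t)}$. Balls for $d$ and $d_t$ are written $B$ and $B_t$. Positive constants $c$ and $C$ depend only on $A$ and $\omega$ unless we say otherwise. We use Shi's derivative estimates and the standard facts in \cite{Hamilton} freely.

\subsection{Compactness and the Heat Equation}\label{sub-heat}

By (\ref{tame-2}), for each $\eps>0$,
\be\label{coarse}
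|d_t-d|\le\eps d+C_\eps\sqrt t .
\ee
With (\ref{tame-1}) this gives $d\le2(t/s)^Cd_t+C\sqrt s$ for $s\le t$. Thus $d/\sqrt t$ is small, or bounded, exactly when $d_t/\sqrt t$ is, uniformly over all $(A,\omega)$-tame flows. Fix $L_0$ so that $B_t(x,\sqrt t)\subset B(x,L_0\sqrt t)$.

A {\em pair} consists of two $(A,\omega)$-tame flows $g,\tg$ from the same metric space $X$. Their smooth structures are not assumed to agree. We measure their difference by
\be
D(x,t)=t^{-1/2}\sup\big\{|d_t(p,q)-\td_t(p,q)|:\ p,q\in B(x,L_0\sqrt t)\big\}\le C .
\ee

\begin{lem}[Compactness]\label{lem-compact}
Consider a sequence of pointed $(A,\omega)$-tame flows, or of pairs, defined on $(0,1]$ or on intervals exhausting $(0,\infty)$. A subsequence converges smoothly to an $(A,\omega)$-tame flow, or a pair, from the pointed Gromov-Hausdorff limit of the initial spaces.
\end{lem}

\begin{proof}
Hamilton's compactness theorem gives a complete limit flow. The initial distances are equicontinuous with respect to the metrics at time $1$, so they subconverge, and (\ref{tame-2}) passes to the limit. For pairs, the identity maps are equicontinuous in both directions. They subconverge to an isometry between the initial spaces of the two limits.
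\end{proof}

Let $P_{s,t}f(x)=\int f\,d\nu_{x,t;s}$ solve the heat equation with data $f$ at time $s$. The $\nu_{x,t;s}$ are probability measures. By (\ref{tame-1}) they satisfy Gaussian upper and lower bounds when $s$ is comparable to $t$. Bochner's formula gives $|\nabla P_{s,t}f|\le P_{s,t}|\nabla f|$. If $0\le f\le N$, then $w=P_{s,t}f$ satisfies Zhang's estimate $(t-s)|\nabla w|^2\le w^2\log(N/w)$ \cite{Zhang}, which integrates to
\be\label{zhang}
w(x')\le\big(Nw(x)\big)^{1/2}\exp\big(d_t(x,x')^2/4(t-s)\big).
\ee

\begin{lem}[Heat Flow from Time Zero]\label{lem-heat}
For all $s<t$ and $n\ge1$ we have $\int d(x,\cdot)^n\,d\nu_{x,t;s}\le C_nt^{n/2}$. If $f$ is $1$-Lipschitz on $X$, then $P_t(f^n)=\lim_{s\to0}P_{s,t}(f^n)$ exists and solves the heat equation. Moreover
\[
|P_tf-f|\le C\sqrt t,\qquad|\nabla P_tf|\le1,\qquad|\nabla P_t(f^2)|^2\le4P_t(f^2).
\]
\end{lem}

\begin{proof}
For $s\ge t/2$ the moment bound follows from the Gaussian bound. In general, split $[s,t]$ dyadically and use Minkowski's inequality. The moment bound gives the existence of the limits and the first estimate. By (\ref{coarse}), the function $\inf_q\{f(q)+(1+\eps)d_s(\cdot,q)\}$ is within $C_\eps\sqrt s$ of $f$, and it is $(1+\eps)$-Lipschitz for $g(s)$. Apply the gradient bound to it and to its square, and let $s\to0$ and then $\eps\to0$.
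\end{proof}

\subsection{Scalar Curvature Controls the Curvature Tensor}\label{sub-control}

From now on $R\ge-k$, where $k\ge0$ and $kT\le1$. We set
\be
y=t(R+2k),\qquad\text{so that}\qquad kt\le y\le C .
\ee

\begin{lem}[Curvature Estimates]\label{lem-y}
\leavevmode
\begin{enumerate}
\item[(a)] For each $\gamma\in(0,1)$ we have $\sqrt t\,|\nabla y|+t|\nabla^2y|\le C_\gamma y^\gamma$.
\item[(b)] If $s\le t$ and $d(x,x')\le L\sqrt t$, then
\[
s|\Rm|(x',s)+y(x',s)\le C_L(t/s)^C\,y(x,t)^{1/16}.
\]
\item[(c)] Given $L$ and $\eps$ there is $\delta>0$ such that $y(x,t)\le\delta$ implies $|d_t-d|\le\eps\sqrt t$ on $B(x,L\sqrt t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Rescale so that $t=1$. The function $u=R+2k\ge0$ satisfies $\Box u=2|\Ric|^2$.

(a) For $\rho\le c$, the heat kernel lower bound shows that the average of $u$ over $B_1(x,\rho)\times[1-2\rho^2,1-\rho^2]$ is at most $Cu(x,1)$. On this set $u$ is within $C_n\rho^n$ of its spacetime Taylor polynomial of degree $n-1$ at $(x,1)$. Rescale parabolically and use the equivalence of norms on such polynomials. This gives $\rho|\nabla u|+\rho^2|\nabla^2u|\le C_n(u+\rho^n)$ at $(x,1)$. Take $\rho=cu^{1/n}$ with $n$ large, or let $\rho\to0$ if $u(x,1)=0$.

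(b) Duhamel's formula gives $u(x,1)\ge2\int_{1/4}^{1/2}P_{\tau,1}|\Ric|^2(x)\,d\tau$. In dimension three $|\Rm|\le C|\Ric|$, so $P_{\tau,1}|\Rm|(x)\le Cy(x,1)^{1/2}$ for some $\tau\in[\frac14,\frac12]$. Since $\Box|\Rm|\le C|\Rm|$ on $[\frac14,1]$, (\ref{zhang}) gives
\[
|\Rm|(x',1)\le CP_{\tau,1}|\Rm|(x')\le C_L\,y(x,1)^{1/4}.
\]
As $k\le y(x,1)$, this proves (b) for $s=t$, with exponent $1/4$.

For $s<1$, chaining the heat kernel lower bound over dyadic times gives $\nu_{x',1;s}(B_s(x',\sqrt s))\ge cs^C$. So this ball contains a point $x''$ with $u(x'',s)\le Cs^{-C}u(x',1)$. Apply the case already proved at $(x'',s)$.

(c) Otherwise Lemma~\ref{lem-compact} gives a limit with $d_1\ne d$. By (b) this limit is flat on $(0,1]$, hence static, and so $d_1=d$.
\end{proof}

We record two consequences. By (b) and interpolation,
\be\label{higher}
t^{1+n/2}|\nabla^n\Rm|\le C_n\,y(x,t)^{1/32}\quad\text{on }B(x,L_0\sqrt t).
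\ee
When $k=0$, the inequality $P_{s,t}R\le R$ gives
\be\label{markov}
\nu_{x,t;s}\{y(\cdot,s)>\delta\}\le sR(x,t)/\delta\longrightarrow0\quad\text{as }s\to0 .
\ee

\subsection{Comparing Two Flows where the Scalar Curvature is Small}\label{sub-power}

Lemma~\ref{lem-y}(c) shows that $D$ is small where $y$ and $\tilde y$ are, but gives no rate. We obtain one by measuring length along curves which avoid the curvature at all smaller scales.

\begin{prop}\label{prop-power}
For a pair with $R,\tilde R\ge-k$ we have $D\le C(y+\tilde y)^c$.
\end{prop}

\begin{proof}
First, there are $\theta\in(0,\frac12)$ and $\delta>0$ such that $y(p,s)\le\delta$ implies
\be\label{kernel}
\nu_{q,s;\theta s}\big(B_{\theta s}(p,\sqrt{\theta s})\big)\ge\theta^{7/4}\qquad\text{for all }q\in B_s(p,\sqrt s).
\ee
Indeed, on a flat flow satisfying (\ref{tame-1}) the left side is at least $c\theta^{3/2}$, with $c$ independent of $\theta$. Choose $\theta$ small, and then choose $\delta$ by compactness and Lemma~\ref{lem-y}(b).

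Write $Y=y+\tilde y$. We estimate $D(x,1)$, and we may assume that $Y(x,1)$ is small and positive. Let $\mathcal B$ be a ball about $x$ of a fixed radius, large enough to contain the curves below. By Lemma~\ref{lem-y}(b), $Y(\cdot,1)\le\sigma:=CY(x,1)^{1/16}$ on $\mathcal B$. Put $s_n=\theta^n$ and $a=1/128$. Say that $p\in\mathcal B$ {\em fails at step} $n\ge1$ if $n$ is the first index with $Y(p,s_n)>(\sigma s_n)^a$.

Suppose $p$ has not failed before step $n$. For $s\in[s_n,1]$, Lemma~\ref{lem-y}(b) gives $s|\Rm|\le C_L(\sigma s)^{a/16}$ on $B(p,L\sqrt s)$, and the same holds for $\tg$. Integrating in time, we find that on $B(p,L\sqrt{s_n})$
\be\label{frozen}
g(s_n)=(1+O(\sigma^{a/16}))\,g(1),\qquad\tg(s_n)=(1+O(\sigma^{a/16}))\,\tg(1).
\ee
Here $L$ is fixed, and large enough to contain the geodesics used below. The Gaussian lower bound for the first step and (\ref{kernel}) for the others give
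\[
\nu_{x,1;s_n}\big(B_{s_n}(p,\sqrt{s_n})\big)\ge cs_n^{7/4},
\]
and likewise for $\tg$.

Now suppose $p$ fails at step $n$. By Lemma~\ref{lem-y}(b), one of $y(\cdot,s_n)$ and $\tilde y(\cdot,s_n)$ is at least $c(\sigma s_n)^{1/8}$ on the ball of radius $\sqrt{s_n}$ about $p$ for the corresponding flow. Take a maximal $2L_0\sqrt{s_n}$-separated set of such points, with $N_n$ elements. For each flow the balls are disjoint. Since $y/t$ and $\tilde y/t$ are supersolutions,
\[
\sigma\ge Y(x,1)\ge cN_n\,s_n^{7/4}(\sigma s_n)^{1/8}/s_n .
\]
Hence $N_ns_n\le C\sigma^{1/2}s_n^{1/8}$. By (\ref{frozen}), the set $E$ of all failing points is covered by sets whose squared $g(1)$-diameters have sum at most $C\sigma^{1/2}$.

A minimizing $g(1)$-geodesic between points of $B(x,L_0)$ divides into boundedly many segments of length at most $c$. Let $p,q$ be the ends of one of them, and use normal coordinates at $p$. The projection of $E$ along the segment has area at most $C\sigma^{1/2}$. So some translate $\gamma$ of the segment, by a vector of length at most $\sigma^{1/8}$, misses $E$. Its $g(1)$-length is at most $d_1(p,q)+C\sigma^{1/8}$. Call its ends $p',q'$.

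For large $n$, cut $\gamma$ at points $p_i$ into arcs of $g(s_n)$-length between $\sqrt{s_n}/2$ and $\sqrt{s_n}$. As $Y(\cdot,s_n)\to0$ uniformly on $\gamma$, (\ref{frozen}) and Lemma~\ref{lem-y}(c) for both flows give
\[
\td_1(p_i,p_{i+1})\le(1+C\sigma^{a/16})\big(d_{s_n}(p_i,p_{i+1})+o(\sqrt{s_n})\big).
\]
Sum, use (\ref{frozen}) again, and let $n\to\infty$. We get $\td_1(p',q')\le d_1(p,q)+C\sigma^{a/16}$.

It remains to move the ends. Let $s=\sigma^b$, with $b\le1/4$ a small constant. By Lemma~\ref{lem-y}(b), each flow changes on $\mathcal B$ by a factor of at most $2$ during $[s,1]$. So $d_s(p,p')\le C\sqrt s$. By (\ref{coarse}), $\td_s(p,p')\le C\sqrt s$, and so $\td_1(p,p')\le C\sqrt s$. The same holds for $q,q'$. Thus $\td_1\le d_1+C\sigma^c$ on $B(x,L_0)$, and we finish by exchanging the two flows.
\end{proof}

\section{Stability of Tame Flows}\label{Sect-stable}

In this section we assume nothing about tangent cones. We prove the following theorem, and then apply it in Subsection~\ref{sub-point} to localize any failure of uniqueness.

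\begin{thm}[Stability]\label{thm-stable}
There are $\eps_0,c_0>0$ and a function $\varpi$ with $\varpi(\tau)\to0$ as $\tau\to0$, depending only on $A$ and $\omega$, with the following property. Suppose a pair on $(0,T]$ has $R,\tilde R\ge-c_0/T$, and $D(\cdot,t_0)\le\eps_0$ on $X$. Then
\be
|d_t-\td_t|\le\varpi(t_0/t)\,(\sqrt t+d_t)\qquad\text{for }t\in[t_0,T].
\ee
\end{thm}

\subsection{A Barrier Made from the Scalar Curvature}

For a symmetric tensor $h$ write $\Rm(h,h)=R_{ikjl}h^{ij}h^{kl}$, with the sign for which $\Rm(g,g)=R$. The next inequality is from \cite{AC}. We give a short proof to show that it needs no sign on $R$.

\begin{lem}[Anderson-Chow]\label{lem-AC}
In dimension three, $R\cdot\Rm(h,h)\le|\Ric|^2|h|^2$.
\end{lem}

\begin{proof}
Diagonalize $h$, with eigenvalues $h_i$, and let $r\in\R^3$ be the diagonal of $\Ric$. Put $\mathbf 1=(1,1,1)$, $w=(h_2h_3,h_1h_3,h_1h_2)$, $\sigma=\langle w,\mathbf1\rangle$ and $v=2w-\sigma\mathbf1$. The coordinate planes have curvatures $R/2-r_i$, so
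\[
R\cdot\Rm(h,h)=-\langle r,\mathbf1\rangle\langle r,v\rangle\le\tfrac12\big(\sqrt3\,|v|+\sigma\big)|r|^2 .
\]
Finally $\sqrt3\,|v|\le2|h|^2-\sigma$, because $\sigma\le|h|^2$ and
\[
(2|h|^2-\sigma)^2-3|v|^2=2\sum_{\rm cyclic}(h_1-h_2)^2(h_1+h_2-h_3)^2 .\qedhere
\]
\end{proof}

\begin{lem}[Barrier]\label{lem-barrier}
Given $\eta\in(0,1)$ and $C_1$, there is $\Lambda>0$ such that $\Theta(Y)=Y^\eta+\Lambda Y$ satisfies
\be
(Y+2\mu^2)\Theta'-2m\Theta\ge\eta\Theta+2\Lambda(\mu^2-mY)
\ee
whenever $0<Y\le C_1$ and $|m|\le C_1\mu$. In this range $-\Theta''\ge c\,\Theta'^2/\Theta$, with $c=c(\eta,C_1)$.
\end{lem}

\begin{proof}
The left side minus the right side is $(1-\eta)\Lambda Y+2\eta Y^{\eta-1}\mu^2-2mY^\eta$. The last two terms have sum at least $-C_1^2Y^{1+\eta}/2\eta$, so a large $\Lambda$ works. The second claim follows from $\Theta'^2/\Theta\le\Theta/Y^2\le CY^{\eta-2}$.
\end{proof}

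\subsection{Smoothing the Identity Map}

\begin{lem}\label{lem-smooth}
There is $\eta\in(0,\frac12)$ such that for each $\eps_1>0$ there is $\eps_0>0$ with the following property. If a pair has $R,\tilde R\ge-k$ and $D(\cdot,t)\le\eps_0$, then there is a diffeomorphism $\Phi:(X,g)\to(X,\tg)$ with $d(\Phi(x),x)\le C\sqrt t$ for which $h=\Phi^*\tg(t)-g(t)$ satisfies
\[
|h|\le\eps_1(y+\tilde y\circ\Phi)^\eta,\qquad t^{n/2}|\nabla^nh|\le C_n .
\]
\end{lem}

\begin{proof}
Take $t=1$. Fix a smooth radial probability measure on $\R^3$ supported in a small ball, of radius depending only on $A$ and $\omega$. Let $\mu_x$ be its image under the exponential map of $g$ at $x$. It lies in a small convex ball of $\tg$. Let $\Phi(x)$ be its center of mass there, that is, the solution $w$ of
\be\label{center}
\int\widetilde{\exp}_w^{\,-1}(p)\,d\mu_x(p)=0 .
\ee
The density of $\mu_x$ is smooth in $x$, and the integrand is smooth in $w$. So $\Phi$ is smooth, with uniform bounds on all derivatives. If the identity is a local isometry, then $\Phi$ is the identity. By Lemma~\ref{lem-compact}, it follows that $\sup|h|\to0$ uniformly as $\eps_0\to0$. Thus $\Phi$ is a covering map. It is homotopic to the identity, so it is a diffeomorphism.

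Suppose $Y=y(x)+\tilde y(x)$ is small. By (\ref{higher}), each metric is $CY^c$-close in $C^4$ to the Euclidean metric in its own normal coordinates at $x$. By Proposition~\ref{prop-power} and polarization, the identity map in these coordinates is within $CY^c$ of an orthogonal map. So the left side of (\ref{center}) is $CY^c$-close, in $C^1$ as a function of $(x,w)$, to its Euclidean model. Hence $|h|(x)\le CY^c$, and this bound is trivial when $Y$ is not small. By Lemma~\ref{lem-y}(b) we may replace $\tilde y(x)$ by $\tilde y(\Phi(x))$ after decreasing $c$. Take the geometric mean of this bound and $|h|\le\sup|h|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-stable}}

Suppose $\Phi_t:(X,g(t))\to(X,\tg(t))$ solves the harmonic map heat flow. Write $\hat g=\Phi_t^*\tg$ and $\Phi_i=d\Phi(e_i)$, where the orthonormal frame evolves by $\partial_te_i=\Ric(e_i)$. Bochner's formula reads
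\be\label{bochner}
\begin{split}
\Box\hat g_{ij}={}&-2\sum_l\langle\nabla_l\Phi_i,\nabla_l\Phi_j\rangle\\
&+2\sum_l\widetilde{\Rm}(\Phi_i,\Phi_l,\Phi_j,\Phi_l)-2\widetilde{\Ric}(\Phi_i,\Phi_j).
\end{split}
\ee

\begin{proof}[Proof of Theorem~\ref{thm-stable}]
Let $k=c_0/T$. Start the harmonic map heat flow at time $t_0$ from the map of Lemma~\ref{lem-smooth}, and let $h=\hat g-g$. Then $\Phi_*g$ is a Ricci-DeTurck flow with background $\tg$. As long as $|h|$ is small, the flow continues, consists of diffeomorphisms, and satisfies $t^{n/2}|\nabla^nh|\le C_n$; see \cite{CZ} and \cite[Appendix A]{BK}. Set
\[
Y=y+\tilde y\circ\Phi_t,\qquad b=2\eps_1(t_0/t)^{\eta/2}\,\Theta(Y).
\]
At time $t_0$ we have $|h|\le b/2$. We claim that $|h|\le b$ for all $t$, if $\eps_1$ and $c_0$ are small.

While this holds, $|h|\le C\eps_1Y^\eta$. Let $\zeta$ denote any quantity bounded by $C\eps_1^{1/2}$. By interpolation $\sqrt t|\nabla h|+t|\nabla^2h|\le\zeta$, so the curvature tensors of $g$ and $\hat g$ differ by at most $\zeta/t$. Also $|\nabla d\Phi|\le C|\nabla h|$. The second line of (\ref{bochner}) equals $2(g^{kl}-\hat g^{kl})\hat R_{ikjl}$. Therefore, where $h\ne0$,
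\be\label{h-eq}
\Box|h|^2\le-2(1-\zeta)|\nabla h|^2+\frac{4m+\zeta}{t}|h|^2,\qquad m=\frac{t\Rm(h,h)}{|h|^2}.
\ee
Put $\mu^2=t^2(|\Ric|^2+|\widetilde{\Ric}|^2\circ\Phi)$, so that $|m|\le C\mu$. Lemma~\ref{lem-AC}, applied to $g$ and to $\hat g$, gives
\be\label{mY}
mY\le\mu^2+\zeta Y+Ckt .
\ee
By the chain rule and Lemma~\ref{lem-y}(a) with $\gamma=1-\eta$,
\be\label{Y-eq}
t\Box Y\ge Y+2\mu^2-C|h|\,t|\tilde\nabla^2\tilde y|\ge Y+2\mu^2-\zeta Y .
\ee

Suppose $\sup|h|/b$ reaches $1$ at a first time. We have $Y\ge kt_0>0$, and all derivatives are bounded. So after passing to a pointed limit, which preserves the inequalities above, we may assume the supremum is attained. At that point $\Box(|h|^2-b^2)\ge0$ and $|\nabla h|\ge|\nabla b|$. By (\ref{h-eq}),
\[
t\Box b\le(2m+\zeta)b+\zeta t|\nabla b|^2/b .
\]
Substitute the definition of $b$, and use (\ref{Y-eq}) and $Y\Theta'\le\Theta$:
\[
(Y+2\mu^2)\Theta'-2m\Theta-t\Theta''|\nabla Y|^2\le\big(\tfrac\eta2+\zeta\big)\Theta+\zeta t\,\frac{\Theta'^2}{\Theta}|\nabla Y|^2 .
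\]
For small $\eps_1$, the gradient term on the left dominates the one on the right. Since $kt\le\min(c_0,Y)$, we have $kt\le c_0^{1/2}\Theta$. Lemma~\ref{lem-barrier} and (\ref{mY}) now give $\eta/2\le C(\eps_1^{1/2}+c_0^{1/2})$. This is false for small $\eps_1$ and $c_0$, which proves the claim.

Thus $|h|\le C(t_0/t)^{\eta/2}$, and by interpolation $|\partial_t\Phi|\le Ct^{-1/2}(t_0/t)^{\eta/4}$. During $[s,2s]$ the point $\Phi(x)$ therefore moves a $d$-distance which is at most $C\sqrt s$, and is $o(\sqrt s)$ as $s/t_0\to\infty$. Summing over dyadic intervals gives $d(\Phi_t(x),x)=o(\sqrt t)$ uniformly as $t/t_0\to\infty$, and so $\td_t(\Phi_t(x),x)=o(\sqrt t)$. Since $\Phi_t$ is a diffeomorphism with bi-Lipschitz constant $1+C(t_0/t)^{\eta/2}$, the theorem follows.
\end{proof}

\subsection{Nonuniqueness Starts at a Point}\label{sub-point}

Call a metric space {\em rigid} if any two tame flows from it, defined on $(0,\infty)$ and with $R\ge0$, coincide.

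\begin{prop}\label{prop-point}
There are $K\ge4$, $L$ and $c_1>0$, depending only on $A$ and $\omega$, such that the following holds for every pair with $R,\tilde R\ge-k$.
\begin{enumerate}
\item[(a)] If the flows differ, then $D(x,t)>\eps_0$ for some $(x,t)$ with $kt\le c_1$.
\item[(b)] For any such $(x,t)$, put $t_n=K^{-n}t$. There are points $z$ and $x_n$, with $x_0=x$, such that $d(x_n,z)\le L\sqrt{t_n}$ and $D(x_n,t_n)>\eps_0$ for all $n\ge0$.
\item[(c)] No tangent cone of $X$ at this point $z$ is rigid.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Otherwise Theorem~\ref{thm-stable}, with $t_0\to0$, gives $d_t=\td_t$ for small $t$. The identity is then a smooth isometry by the Myers-Steenrod theorem, and the flows agree at later times by \cite{CZ}.

(b) Choose $K$ so that the conclusion of Theorem~\ref{thm-stable} at $t=Kt_0$ gives $|d_t-\td_t|\le\eps_0\sqrt t/2$ wherever $d\le2L_0\sqrt t$. We claim that for suitable $L$ and $c_1$ there is $x_1$ with $d(x,x_1)\le L\sqrt t/2$ and $D(x_1,t/K)>\eps_0$. If not, take counterexamples with $L\to\infty$ and $kt\to0$, and rescale so that $t=1$. They subconverge to a pair with $R,\tilde R\ge0$ and $D(\cdot,1/K)\le\eps_0$. In the limit $|d_1-\td_1|\ge\eps_0$ at two points with $d\le2L_0$, contrary to the choice of $K$. Now iterate the claim and let $z=\lim x_n$.

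(c) Given $r_j\to0$, choose $n$ with $t_n\in[r_j^2,Kr_j^2]$, and rescale by $1/r_j$ at $z$. The limit is a pair on $(0,\infty)$ from the tangent cone, with $R,\tilde R\ge0$. By (b) its two flows differ at some time in $[1,K]$.
\end{proof}

\section{Ricci Flows from Cones}\label{Sect-cones}

Here we prove the following theorem and deduce Theorem~\ref{thm-main}.

\begin{thm}[Rigidity]\label{thm-rigid}
Every Alexandrov space of nonnegative curvature is rigid.
\end{thm}

In the lemmas of this section all flows are tame, are defined on $(0,\infty)$, and have $R\ge0$. We take $k=0$, and constants may also depend on the cone. If $R$ vanishes somewhere the flow is flat, so in the maximum principle arguments we may assume $R>0$.

\subsection{Euclidean Space and Wedges}

A {\em wedge} is the product of $\R$ with the cone over a circle of length less than $2\pi$. Its {\em edge} is its singular line.

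\begin{lem}[Splitting]\label{lem-split}
A flow from $\R^3$ is static, so $\R^3$ is rigid. A flow from a wedge is invariant under translation along the edge.
\end{lem}

\begin{proof}
Let $z$ be the coordinate on the factor $\R$, and let $\rho$ be the distance to the edge. For $\R^3$ let $z$ be any unit linear function, put $\rho=\infty$, and omit the terms $\chi$ and $\psi$ below. We will show that $h=\nabla^2P_tz$ vanishes. We first claim that for every $N$,
\be\label{hess}
\sqrt t\,|h|\le C_N\big(y^{3/4}+(1+\rho^2/t)^{-N}\big).
\ee
Parabolic regularity gives $\sqrt t|h|\le C$. So fix $(x,t)$ at which $y$ and $t/\rho^2$ are small, and write $\rho=\rho(x)$.

Choose a $C$-Lipschitz map $f:X\to\R^3$ with $f^3=z$ which maps $B(x,2c\rho)$ isometrically onto a Euclidean ball. Let $u(\cdot,s)=P_sf$ and $\Gamma^{ij}=\langle\nabla u^i,\nabla u^j\rangle-\delta^{ij}$. On $B(x,c\rho)$, the matrix $\Gamma$ tends to zero uniformly as $y$ and $s/\rho^2$ do. Indeed, a rescaled limit is the static flow on $\R^3$, and on it $u=f$ is an isometry.

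We have $\Box\Gamma^{ij}=-2\langle\nabla^2u^i,\nabla^2u^j\rangle$. Where $\Gamma$ is small, the $u^i$ are coordinates, so $|\nabla^2u|\le C|\nabla\Gamma|$. There $\Box|\Gamma|^2\le-2(1-C|\Gamma|)|\nabla\Gamma|^2$, and hence $|\Gamma|^{9/8}$ is a subsolution. Put $\chi=P_s\big((d(x,\cdot)/\rho)^n\big)$ and consider
\[
v=\big(|\Gamma|^{9/8}-C_n\,tR-C_n\chi\big)_+\qquad\text{on }B(x,c\rho)\times(0,t].
\]
Here $t$ is fixed, so $tR\ge y$. Since $\Gamma$ is bounded, for large $C_n$ the function $v$ vanishes wherever $y$ is not small. By Lemma~\ref{lem-heat} and Jensen's inequality it also vanishes near the boundary of the ball. Extended by zero, it is a bounded subsolution on $X\times(0,t]$. By (\ref{markov}), $P_{s,t}v\to0$ as $s\to0$. So $v=0$ at time $t$.

Let $\sigma=y(x,t)+(\sqrt t/\rho)^n$. By Lemma~\ref{lem-y}(a), $|\nabla y^{1/20}|\le C/\sqrt t$, so $y+\chi\le C_n\sigma$ on $B_t(x,\sigma^{1/20}\sqrt t)$. Thus $|\Gamma|\le C_n\sigma^{8/9}$ on this ball. All derivatives of $\Gamma$ are bounded at scale $\sqrt t$, so Taylor's formula of order $20$ gives $\sqrt t|\nabla\Gamma|(x,t)\le C_n\sigma^{8/9-1/20}\le C_n\sigma^{3/4}$. This proves (\ref{hess}).

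The Hessian $h$ solves the Lichnerowicz heat equation. So $t\Box|h|\le2m|h|$, where now $m$ is the maximum of $t\Rm(e,e)$ over unit symmetric tensors $e$. Take $\eta=3/4$ and $\mu=t|\Ric|$. Lemmas~\ref{lem-AC} and~\ref{lem-barrier} give
\[
t\Box\Theta(y)\ge(2m+\tfrac34)\Theta(y).
\]
Let $\xi=(P_t\rho)^2/t$ and $\psi=(1+\xi)^{-N}$. From $|\nabla P_t\rho|\le1$ we get
\[
t\Box\psi\ge\Big(\frac{N\xi}{1+\xi}-\frac{4N(N+1)}{1+\xi}\Big)\psi .
\]
Fix $N\ge4\sup|m|+2$. Then $t\Box\psi\ge(2m+1)\psi$ outside a region $\{\xi\le C\}$, and the defect inside it is bounded. In that region $y\ge c$, since otherwise a rescaled limit would be a flat manifold isometric to the wedge. So for large $\Lambda'$ the function $b=t^{-2/3}(\Lambda'\Theta(y)+\psi)$ satisfies $t\Box b\ge2mb$. At time $s$, (\ref{hess}) gives $|h|\le Cs^{1/6}b$, and by the maximum principle this persists for $t\ge s$. Letting $s\to0$ gives $h=0$.

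Therefore $P_tz=z$, and $\nabla z$ is parallel and independent of time. It has length $1$ because $d_t\to d$. Its flow preserves each $g(t)$. In time $a$ it raises $z$ by $a$ and moves points by at most $a$, so it is the translation. On $\R^3$ we obtain a parallel frame, so the flow is flat and static.
\end{proof}

\subsection{The Flow is a Gradient Expander}

Let $X$ be a metric cone with vertex $o$ and dilations $S_\lambda$. Put $r=d(o,\cdot)$ and $F=P_t(r^2/2)$. This potential is also used in \cite{CLP}, under stronger curvature assumptions. Let $\Sigma$ be the edge if $X$ is a wedge, and let $\Sigma=\{o\}$ otherwise.

\begin{lem}[Self-Similarity]\label{lem-soliton}
Suppose every point outside $\Sigma$ has a rigid tangent cone. Then every flow from $X$ satisfies $S_\lambda^*g(\lambda^2t)=\lambda^2g(t)$, the dilations are generated by $\nabla F$, and
\be\label{soliton}
\nabla^2F=g+2t\Ric .
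\ee
\end{lem}

\begin{proof}
The flows $g$ and $\lambda^{-2}S_\lambda^*g(\lambda^2t)$ form a pair. By Proposition~\ref{prop-point}, any $(x,t)$ with $D(x,t)>\eps_0$ lies within $L\sqrt t$ of $\Sigma$. By Lemma~\ref{lem-split} we may assume it lies within $L\sqrt t$ of $o$. But there $S_\lambda$ moves points by at most $C|\lambda-1|\sqrt t$, so $D\le\eps_0$ when $\lambda$ is close to $1$. Hence the two flows coincide for $\lambda$ near $1$, and so for all $\lambda$.

The maps $S_{e^a}$ form a continuous group of diffeomorphisms, so they are generated by a smooth vector field $V$ \cite[Chapter V]{MZ}. It satisfies $\mathcal L_Vg=2g+4t\Ric$. The Bianchi identity then gives $\Delta V+\Ric(V)=0$. So both $V$ and $\nabla F$ solve $\partial_tU=\Delta U+\Ric(U)$. Every solution of this equation has
\be\label{vector}
\Box|U|^2=-2|\nabla U|^2\le0 .
\ee

We next show that $|V|^2\le2F$. Work at time $1$ near a point $p$, and let $U=V/(r(p)+1)$. The tensor $\mathcal L_Ug$ and its derivatives are bounded. In time $a\le1$ the flow of $U$ moves points near $p$ by a $d$-distance of at most $Ca$. We claim that $N=|U|(p)+|\nabla U|(p)$ is bounded. Indeed, $\nabla^2U=\Rm*\,U+\nabla\mathcal L_Ug$ schematically. So if $N\to\infty$ along a sequence of points, $U/N$ would subconverge to a nonzero Killing field whose flow moves no point.

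If $y(p,1)$ is small enough, Lemma~\ref{lem-y}(c) therefore gives, for small $a>0$,
\[
a|U|(p)\le\frac{a\,r(p)}{r(p)+1}+Ca^2+\eps .
\]
Take $a=\sqrt\eps$ and rescale. At any time $s$ we have $|V|\le C(r+\sqrt s)$ everywhere, and $|V|\le r+C\sqrt\eps(r+\sqrt s)$ where $y\le\delta(\eps)$. By (\ref{vector}), (\ref{markov}) and the moment bounds,
\[
|V|^2\le\limsup_{s\to0}P_{s,t}|V|^2\le2F .
\]

Self-similarity gives $VF+2t\partial_tF=2F$, and Lemma~\ref{lem-heat} gives $|\nabla F|^2\le2F$. Using parabolic regularity in the last step,
\[
|V-\nabla F|^2\le4F-2VF=4t\Delta F\le C\sqrt t\,(r+\sqrt t).
\]
The left side is a subsolution by (\ref{vector}). Applying $P_{s,t}$ and letting $s\to0$ shows that $V=\nabla F$.
\end{proof}

\subsection{The Expander has Nonnegative Sectional Curvature}

\begin{lem}\label{lem-sec}
The flows in Lemma~\ref{lem-soliton} have nonnegative sectional curvature.
\end{lem}

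\begin{proof}
Put $\rho^2=2F$, $\sigma=t/\rho^2$ and $Z=R+\rho^{-2}$, so that $tZ=y+\sigma$. Then $\Box\rho^2=0$, $|\nabla\rho|\le1$, and $|\nabla F|^2=2F-2t\Delta F\ge\rho^2-Ct$. Differentiating (\ref{soliton}) gives, up to the sign convention in the first identity,
\[
R_{ijkl}\nabla^lF=2t(\nabla_iR_{jk}-\nabla_jR_{ik}),\qquad\Ric(\nabla F)=-t\nabla R .
\]
Self-similarity gives $\mathcal L_{\nabla F}\Ric=-2t\partial_t\Ric$. Contract the first identity with $\nabla^iF$. Use self-similarity for its first term, and the derivative of the second identity for its second term. The result is
\[
|\Rm(\cdot,\nabla F,\cdot,\nabla F)|\le C(t^2|\nabla^2\Rm|+t|\Rm|).
\]
Let $e=\nabla F/|\nabla F|$. For small $\sigma$, (\ref{higher}) and Lemma~\ref{lem-y}(a) give
\[
t|\Rm(\cdot,e,\cdot,e)|\le C\sigma y^{1/32},\qquad t|\Ric(e)|\le C\sigma^{1/2}y^{3/4}.
\]
Both bounds are $o(y+\sigma)$ as $\sigma\to0$. They control every entry of the curvature operator except the curvature of the plane $e^\perp$, which is $R/2-\Ric(e,e)$. Let $a\le b\le c$ be the principal sectional curvatures and put $\ell=\max(-a,0)$. We have shown that
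\be\label{far}
\ell=o(Z)\quad\text{and}\quad|\Rm|\le CZ\qquad\text{as }\sigma\to0 .
\ee

Where $\ell>0$, Hamilton's evolution equation gives $\Box\ell\le Q\ell$ in the barrier sense, with $Q=2(a^2+bc)/a\le2c$. As in the Hamilton-Ivey estimate,
\be\label{ivey}
\Box R-QR=\frac4{|a|}\big(b^2(c-a)+c^2(b-a)\big)>0 .
\ee
Let $\Psi=e^{\Lambda\sigma}Z$. For small $\sigma$ we have
\begin{gather*}
\Box\sigma\ge(1-8\sigma)\rho^{-2},\qquad|\nabla\sigma|\le2\sigma/\rho,\\
|\nabla Z|/Z\le C\sigma^{-3/4}/\rho,\qquad\Box Z/Z\ge Q-C\rho^{-2}.
\end{gather*}
The third bound is Lemma~\ref{lem-y}(a). The fourth uses (\ref{far}), (\ref{ivey}) and $\Box\rho^{-2}\ge-8\rho^{-4}$. Hence
\[
\Box\Psi/\Psi\ge Q+\big(\Lambda-C-C\Lambda\sigma^{1/4}-4\Lambda^2\sigma^2\big)\rho^{-2}.
\]
Choose $\Lambda$ large and then $\sigma_0$ small. Then $\Box\Psi>Q\Psi$ wherever $\ell>0$ and $\sigma\le\sigma_0$.

At each time the set $\{\sigma\ge\sigma_0\}$ is compact, and we may take it to be nonempty. Let $m_0$ be the maximum of $\ell/R$ on it. The function $(\ell-m_0R)/\Psi$ is invariant under parabolic dilation. It is nonpositive on that set, and by (\ref{far}) its upper limit at infinity is nonpositive. If it had a positive maximum $m_1$, then $\ell-m_0R-m_1\Psi$ would attain a spacetime maximum of $0$ at a point where its heat operator is negative. This is impossible, so $\ell\le m_0R$ everywhere, with equality somewhere. If $m_0>0$, this contradicts (\ref{ivey}) in the same way. So $\ell=0$.
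\end{proof}

\subsection{Two Expanders from the Same Cone Agree}

Uniqueness under nonnegative sectional curvature is the subject of \cite{FLS}. We include a proof of the case we need. It uses the fact that harmonic map heat flow into a nonnegatively curved Ricci flow preserves $1$-Lipschitz maps; compare Lee-Tam \cite{LT}.

\begin{lem}\label{lem-compare}
A cone satisfying the hypothesis of Lemma~\ref{lem-soliton} is rigid.
\end{lem}

\begin{proof}
Let $g$ and $\tg$ be two flows. By Lemma~\ref{lem-sec} and the distance distortion estimate \cite[Lemma 8.3]{Perelman}, both satisfy $d-C\sqrt t\le d_t\le d$.

Fix $\tau>0$ and put $\bar d=\td_\tau$, so that $\bar d\le d_s+C\sqrt s$. For small $s$ we construct an almost $1$-Lipschitz map $(X,g(s))\to(X,\tg(\tau))$. In this construction constants may depend on $\tau$. Let $\mu_x$ be the heat kernel measure of the fixed metric $g(s)$ at time $\sigma=\sqrt s$. Since $\Ric\ge0$, we have $\int d_s(x,\cdot)^4d\mu_x\le C\sigma^2$. Also, the gradient of $x\mapsto\int f\,d\mu_x$ is at most $\operatorname{Lip}f$, and at most $\sigma^{-1/2}\|f\|_{L^2(\mu_x)}$ \cite[Section 4.7]{BGL}.

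Let $\xi(w,p)$ be the vector $\exp_w^{-1}(p)$ for $\tg(\tau)$, multiplied by a cutoff function of $\bar d(w,p)$ supported below the injectivity radius. Put $\Xi(x,w)=\int\xi(w,p)\,d\mu_x(p)$. Then $\Xi(x,x)=O(\sqrt\sigma)$, and $\nabla_w\Xi=-I+O(\sqrt\sigma)$ when $\bar d(w,x)=O(\sqrt\sigma)$. So $\Xi(x,\cdot)$ has a unique zero $\Phi(x)$ within $O(\sqrt\sigma)$ of $x$, and $\Phi$ is smooth.

For a unit vector $e$ at $w$ and a small fixed $\rho$, the function $\langle\xi(w,\cdot),e\rangle$ differs from $\bar d(\exp_w(-\rho e),\cdot)-\rho$ by $O(\bar d(w,\cdot)^2)$. The latter is within $C\sqrt s$ of a function which is $1$-Lipschitz for $d_s$. The total error is $O(\sigma)$ in $L^2(\mu_x)$. The two gradient bounds now give $|\nabla_x\langle\Xi,e\rangle|\le1+C\sqrt\sigma$. So $\Phi$ is $(1+C\sqrt\sigma)$-Lipschitz.

Run the harmonic map heat flow from $g(t)$ to $\tg(\tau+t-s)$, starting from $\Phi$ at $t=s$. It exists while its gradient is bounded; see \cite{HT}. Let $\lambda_1\ge\lambda_2\ge\lambda_3$ be the singular values of $d\Phi$, and let $\tilde K_{ij}\ge0$ be the corresponding sectional curvatures of the target. By (\ref{bochner}), in the barrier sense,
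\[
\Box\lambda_1^2\le2\lambda_1^2\sum_{l\ne1}\tilde K_{1l}(\lambda_l^2-1)\le C\tau^{-1}\lambda_1^2(\lambda_1^2-1)_+ .
\]
So on bounded time intervals $\lambda_1\le1+o(1)$ as $s\to0$. Parabolic regularity gives $|\partial_t\Phi|\le C(t-s)^{-1/2}$, with $C$ independent of $\tau$. Summing over $[s,s+\tau]$ and then over dyadic intervals gives $d(\Phi_t(x),x)\le C\sqrt{t+\tau}$.

Let $s\to0$ and then $\tau\to0$. A subsequence converges to a harmonic map heat flow of $1$-Lipschitz maps $\Phi_t:(X,g(t))\to(X,\tg(t))$ with $d(\Phi_t(x),x)\le C\sqrt t$. Each $\Phi_t$ is properly homotopic to the identity, so it is onto.

Let $w=\tilde F\circ\Phi-F$. By (\ref{soliton}) we have $\tilde\nabla^2\tilde F\ge\tg$, so the chain rule gives
\[
\Box w\ge\sum_i(1-\lambda_i^2)\ge0 .
\]
Also $|w|\le C\sqrt t(r+\sqrt t)$, and hence $w\ge0$. Since $\Phi_t$ is onto, $\min\tilde F\ge\min F$ at each time. Exchanging the flows gives equality. So $w$ vanishes at any point which $\Phi_t$ maps to a minimum of $\tilde F$. By the strong maximum principle $w\equiv0$, and every $\lambda_i$ equals $1$. Thus $\Phi_t$ is a local isometry. It is then harmonic, so it is independent of $t$, and it must be the identity.
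\end{proof}

\subsection{Proofs of Theorems~\ref{thm-rigid} and~\ref{thm-main}}

\begin{proof}[Proof of Theorem~\ref{thm-rigid}]
Euclidean space is rigid by Lemma~\ref{lem-split}. Wedges are then rigid by Lemma~\ref{lem-compare}.

Let $X$ be a nonnegatively curved cone which has a tame flow. A tangent cone at a point other than $o$ is the product of $\R$ with a nonnegatively curved cone \cite[Chapter 10]{BBI}. By Lemma~\ref{lem-compact} it is a three-manifold without boundary, so it is $\R^3$ or a wedge. Hence $X$ is rigid by Lemma~\ref{lem-compare}. Finally, the tangent cones of any nonnegatively curved space with a tame flow are such cones, and Proposition~\ref{prop-point} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Use the isometry to regard the flows as a pair. It suffices to prove the second statement. Suppose it fails for a sequence of pairs with $\delta_j\to0$. Let $z_j$ be the points given by Proposition~\ref{prop-point}. Choose scales $r_j$ at which $(X_j,d/r_j,z_j)$ is $\delta_j$-close to a nonnegatively curved space. Take them so small that $k_jr_j^2\to0$, that $T_j/r_j^2\to\infty$, and that some $t_n$ lies in $[r_j^2,Kr_j^2]$. The rescaled pairs subconverge to a pair on $(0,\infty)$ with $R,\tilde R\ge0$, from an Alexandrov space of nonnegative curvature. By Proposition~\ref{prop-point}(b) its flows differ. This contradicts Theorem~\ref{thm-rigid}.
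\end{proof}

\section{Scalar Curvature of Limit Spaces}\label{Sect-limit}

In Subsection~\ref{sub-def} we define a lower scalar curvature bound for metric spaces. In Subsection~\ref{sub-extreme} we test it on the extreme limit space.

\subsection{A Generalized Lower Bound on Scalar Curvature}\label{sub-def}

\begin{defn}
Let $\mathcal X$ be the class of compact metric spaces which have a nonnegatively curved tangent cone at each point, and have a tame flow with scalar curvature bounded from below. For $X\in\mathcal X$ put
\[
\Scal_{\min}(X)=\lim_{t\to0}\,\min R_{g(t)} .
\]
\end{defn}

The limit exists by monotonicity. By Theorem~\ref{thm-main} it depends only on the distance function of $X$. For a smooth metric it is the minimum of the scalar curvature.

\begin{thm}\label{thm-scalar}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose $X_j\to X$ in the Gromov-Hausdorff sense, where $X$ is compact and has a nonnegatively curved tangent cone at each point. Suppose each $X_j$ has an $(A,\omega)$-tame flow on $(0,T]$ with $R\ge\kappa$. Then $X\in\mathcal X$ and $\Scal_{\min}(X)\ge\kappa$. The whole sequence of flows converges smoothly to the flow from $X$.
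\item[(b)] A continuous metric tensor on a closed three-manifold which is a uniform limit of smooth metrics with $R\ge\kappa$ defines a space in $\mathcal X$ with $\Scal_{\min}\ge\kappa$.
\item[(c)] Every compact noncollapsed limit of closed three-manifolds with a uniform lower Ricci bound lies in $\mathcal X$. Any tame flow from it with scalar curvature bounded below has Ricci curvature bounded below.
\end{enumerate}
\end{thm}

Before the proof we give a criterion for tameness.

\begin{lem}\label{lem-criterion}
Let $d$ be a metric inducing the topology of a closed three-manifold $M$. Suppose $\partial_t\hat g=-2\Ric+\mathcal L_W\hat g$ on $(0,T]$, and that as $t\to0$,
\begin{gather*}
t|\Rm|\to0,\qquad\inj\ge c\sqrt t,\qquad|W|\le C/\sqrt t,\\
|d_{\hat g(t)}-d|\le o(1)\,d+C\sqrt t ,
\end{gather*}
uniformly on $M$. Then there is a tame flow from $(M,d)$ whose slices are isometric to $\hat g(t)$. All tangent cones of $(M,d)$ are Euclidean.
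\end{lem}

\begin{proof}
Let $\chi_t$ be the flow of $-W$ with $\chi_T$ the identity. Then $g=\chi_t^*\hat g$ is a Ricci flow. The maps $\chi_t$ converge to a continuous surjection $\chi_0$, with $d(\chi_t,\chi_0)\le C\sqrt t$. So $d_0=\chi_0^*d$ satisfies $|d_t-d_0|\le o(1)d_0+C\sqrt t$. Since $d_0$ is bounded, a large value of $d_0/\sqrt t$ forces $t$ to be small. This gives the part of (\ref{tame-2}) where $d_0\ge\sqrt t$.

As $t|\Rm|\to0$, we have $d_t\le C(t/s)^{1/4}(d_0+\sqrt s)$ for $s\le t$. Letting $s\to0$ shows that $\chi_0$ is injective. Taking $s=d_0^2$ gives $d_t\le Ct^{1/4}d_0^{1/2}$ where $d_0\le\sqrt t$, which completes (\ref{tame-2}). Any blow-up of the flow is flat and static with infinite injectivity radius, so it is $\R^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-scalar}]
Part (a) follows from Lemma~\ref{lem-compact} and Theorem~\ref{thm-main}.

For (b), there is a Ricci-DeTurck flow $\hat g(t)$ with $R\ge\kappa$ which converges uniformly to the given tensor, and has $|\nabla^n\hat g|\le C_nt^{-n/2}$ for a smooth background metric \cite{Simon02,BG}. Its blow-ups are constant tensors, so $t|\Rm|\to0$. Apply Lemma~\ref{lem-criterion}.

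For (c), Simon constructed a flow which satisfies (\ref{tame-1}), $\Ric\ge-C$, and $d-C\sqrt t\le d_t\le e^{Ct}d$ \cite{Simon12}. It is tame, with $\omega(\rho)=C\min(\rho,1)$. The tangent cones are metric cones \cite{CC} over two dimensional $\mathrm{RCD}(1,2)$ spaces \cite{Ketterer}. These links have curvature at least $1$ in the sense of Alexandrov \cite{LS}, so the cones are nonnegatively curved. Apply Theorem~\ref{thm-main}.
\end{proof}

\subsection{The Ricci Flow of the Extreme Limit Space}\label{sub-extreme}

Fix $\beta\ge2$. On $\Sph^2\times\Sph^1$, with $r$ the polar distance on $\Sph^2$, let
\[
G(t)=g_{\Sph^2}+f^2d\varphi^2,\qquad f=\beta+\log\frac{1+t}{w},\qquad w=\sin^2r+t .
\]
The sequence of \cite{STW} is $g_j=G(a_j)$ with $a_j$ decreasing to $0$. It is shown there that $g_j$ has nonnegative scalar curvature, and increases to $g_\infty=G(0)$, with convergence in $W^{1,p}$ for $p<2$. Let $d_\infty=\lim d_{g_j}$. The space $X_\infty=(\Sph^2\times\Sph^1,d_\infty)$ is studied in \cite{STY}.

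\begin{thm}\label{thm-extreme}
The space $X_\infty$ has a tame flow with $R\ge0$, and this is its only tame flow with scalar curvature bounded below. The Ricci flows of the $g_j$ exist for a uniform time and converge smoothly to it. In a DeTurck gauge, it converges to $g_\infty$ in $W^{1,p}$ as $t\to0$, for every $p\in[1,2)$.
\end{thm}

\begin{proof}
We use $G(t)$ as an approximate solution. Put $e=1/(fw)$. Since $|\nabla^nf|\le C_nw^{-n/2}$ for $n\ge1$, we have
\[
|\nabla^n\Rm_G|+|\nabla^n\partial_tG|\le C_n\,e\,w^{-n/2},\qquad\inj(G(t))\ge c\sqrt t .
\]
As $fw$ increases with $w$, we also have $te\le1/\log(1/t)$. We claim that for small $t$,
\be\label{e-barrier}
(\partial_t-\Delta_G)(te)\ge e/5 .
\ee
Where $w\ge\sqrt t$, the left side is $(1+O(\sqrt t))e$. Where $w\le\sqrt t$, the terms containing derivatives of $f$ are $O(e/f)=o(e)$. There $\Delta_{\Sph^2}w=4+O(w)$ and $|\nabla w|^2=4(w-t)(1+O(w))$. With $q=t/w$, the left side is therefore $(1-5q+8q^2+o(1))e$. The quadratic is at least $7/32$, which proves the claim.

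Let $\hat g_j$ be the Ricci-DeTurck flow with background $G(t)$ which starts from $g_j$ at time $a_j$. It has $R\ge0$. While $h=\hat g_j-G$ is small,
\[
(\partial_t-\hat g_j^{kl}\nabla_k\nabla_l)|h|^2\le-2(1-C|h|)|\nabla h|^2+Ce|h| .
\]
Let $b=\Lambda te$. At a first point where $|h|=b$ this gives
\[
(\partial_t-\Delta_G)b\le Ce+Cb|\nabla^2b|+C|\nabla b|^2\le Ce+C\Lambda be .
\]
This contradicts (\ref{e-barrier}) if we choose $\Lambda$ large, and then $T$ so small that $b$ is small on $(0,T]$. So $|h|\le\Lambda te$ on $[a_j,T]$. The function $e$ is comparable on parabolic cylinders of size $c\sqrt t$, and $h$ vanishes initially. Parabolic estimates therefore give
\be\label{h-extreme}
t^{n/2}|\nabla^nh|\le C_n\,te\le C_n/\log(1/t).
\ee
Thus the flows exist up to time $T$, and subconverge smoothly to a flow $\hat g(t)$ on $(0,T]$ with $R\ge0$ which satisfies (\ref{h-extreme}).

By (\ref{h-extreme}), $t|\Rm|\to0$ and the DeTurck field has $|W|\le C/\sqrt t$. The distance distortion estimate gives $d_{\hat g_j(t)}\ge d_{g_j}-C\sqrt t$. Hence
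\[
d_\infty-C\sqrt t\le d_{\hat g(t)}\le(1+o(1))\,d_{G(t)}\le(1+o(1))\,d_\infty .
\]
In particular $d_\infty$ induces the manifold topology, and Lemma~\ref{lem-criterion} applies. Uniqueness follows from Theorem~\ref{thm-main}. So all subsequential limits are isometric, and the whole sequence converges up to diffeomorphisms.

Finally, measure with the product metric $g_{\Sph^2}+d\varphi^2$ and its connection $\overline\nabla$. By (\ref{h-extreme}),
\[
|h|+|\overline\nabla h|\le Cf^C\sqrt t/w\le Cf(r,0)^C/\sin r .
\]
The middle term tends to zero away from the poles, and the last term is in $L^p$ for $p<2$. So $h\to0$ in $W^{1,p}$ by dominated convergence, while $G(t)\to g_\infty$ in $W^{1,p}$ by \cite{STW}.
\end{proof}

\subsection{Remarks and Conjectures}

\begin{rmrk}
Tameness is a hypothesis in Theorem~\ref{thm-main}. We have not shown that a lower bound on scalar curvature, together with some noncollapsing condition, produces a tame flow. The drawstrings of Kazaras and Xu \cite{KX} show that distances may degenerate under such a bound. To include them one would need a weaker notion of initial data than (\ref{tame-2}).
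\end{rmrk}

We used the hypothesis on tangent cones only to exclude the point $z$ of Proposition~\ref{prop-point}, and we were not able to remove it. This leaves the following conjecture.

\begin{conj}
Every metric space has at most one three dimensional tame flow with scalar curvature bounded from below.
\end{conj}

\end{document}
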